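# The optimal Hölder exponent for the porous medium equation with large exponent or in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no bounded nonnegative solution of the porous medium equation is less regular than the radial hole-filling solution of Aronson and Graveleau, provided that $m$ is large or the dimension is large. This determines the optimal Hölder exponent, including the endpoint, for all $m\ge m_0$ in every dimension $n\ge2$, and for each $m>1$ in all but finitely many dimensions. No symmetry, nondegeneracy or free boundary regularity is assumed.

## 1. Introduction

After a linear change of time, the porous medium equation reads
$$m u_t=\Delta u^m,\qquad u\ge0,\quad m>1,\quad x\in\mathbb R^n. \tag{1}$$
We call $v=u^{m-1}$ the pressure, and write $\bar m=m/(m-1)$.

For $n\ge2$, Aronson and Graveleau [AG] constructed a solution whose zero set is a ball that shrinks to a point (see also [AA1]). Precisely, there is an exponent $\beta=\beta(n,m)\in(0,1)$ such that, with
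$$\gamma=\frac{\beta}{m-1},\qquad b=\frac1{2-\beta},\qquad L=(-t)^b,$$
equation (1) has a weak solution
$$G(x,t)=L^\gamma g(|x|/L),\qquad t<0.$$
The pressure profile $a=g^{m-1}$ vanishes on $[0,y_0]$ and is positive on $(y_0,\infty)$. It is $C^1$ on $[y_0,\infty)$ with positive slope at $y_0$, and $a(y)/y^\beta$ has a finite positive limit at infinity. Thus $G(x,0)=\mathrm{const}\cdot|x|^\gamma$.

### Previous results

Bounded solutions are Hölder continuous with some unspecified exponent [CF, DF]. For $n=1$ the pressure is Lipschitz, which is optimal [AC]. For $n\ge2$, the solution $G$ shows that the exponent of $u$ cannot exceed $\gamma$. The following is known in the other direction.

- The pressure is Lipschitz after a waiting time [CVW], locally after a time lag [GS], and under a cone monotonicity condition [LWZ]. These results do not give the exponent at the moment a hole closes.
- Bernstein estimates, due to Bénilan and developed by David and Santambrogio [DS], give explicit exponents when $(m-1)^2(n-1)<1$.
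- $G$ describes the closing of radial holes [AA1]. However, nonradial self-similar hole-filling solutions also exist [AA2].

Focusing solutions have long been the natural candidates for the worst case; see [GV] for the same expectation for the $p$-Laplacian. To my knowledge, the optimal exponent has not been identified for any $n\ge2$ and $m>1$. It appears as an unknown $\alpha_0$ in the theorem of Araújo, Maia and Urbano [AMU] on the inhomogeneous equation.

### New results

**Theorem 1.** For every $\epsilon>0$ there is $N(\epsilon)$ with the following property. Let
$$n\ge2,\qquad m\ge1+\epsilon,\qquad n+m\ge N(\epsilon).$$
Then $\gamma<1$, and every weak solution $0\le u\le1$ of (1) in $B_4\times(-4,0]$ satisfies
$$|\nabla u^{1/\gamma}|+|\partial_t u^{(2-\beta)/\gamma}|\le C(n,m)\qquad\text{in }B_1\times(-1,0].$$

Consequently
$$u\in C_x^{\gamma}\cap C_t^{\gamma/(2-\beta)},\qquad v\in C_x^\beta\cap C_t^{\beta/(2-\beta)}.$$
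All four exponents are optimal, because $G(x,0)=\mathrm{const}\cdot|x|^\gamma$ while $G(x,t)=0$ for $|x|=y_0|t|^b$.

The theorem covers all dimensions once $m$ exceeds an absolute constant. It also covers each fixed $m>1$, for instance $m=2$, in all sufficiently high dimensions.

The limit $\beta\to0$ as $m\to\infty$ is known [AGV]. Our estimates also give the size of the optimal exponent.

**Proposition 2.** As $m\to\infty$,
$$\beta(2,m)\sim\frac2{\log m},\qquad \beta(n,m)\sim m\,|S^{n-1}|\Big(\frac{n-2}{2\pi m}\Big)^{n/2}\quad(n\ge3).$$
For fixed $m$, $\beta(n,m)^{2/n}\to e^{1-1/m}/m$ as $n\to\infty$.

For nonnegative solutions, the next result replaces the threshold $\alpha_0/m$ of [AMU] by $\gamma$, which cannot be raised.

**Corollary 3.** Let $n,m$ be as in Theorem 1. Let $u\ge0$ be a locally bounded weak solution of $mu_t-\Delta u^m=F\in L^r_tL^q_x$, where $\frac1r+\frac n{2q}<1$. Then $u$ is $C^\sigma$ in $x$, locally uniformly in $(x,t)$, whenever
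$$0<\sigma<\gamma,\qquad \sigma\le\frac{(2q-n)r-2q}{q\,[mr-(m-1)]}.$$

I do not compute $N(\epsilon)$. The remaining pairs $(n,m)$, and sign-changing solutions, are not treated.

### Method and standard tools

We test $u-G$ against an explicit solution $\psi$ of the adjoint linearized equation. Outside the hole of $G$, the time derivative of $\int\psi(u-G)$ is a convexity remainder multiplied by $\Delta\psi$.

The main observation is that this derivative has a favourable sign throughout the region where $G$ degenerates, whatever the geometry of $\{u=0\}$. Outside that region $G$ is almost constant and $\psi$ is almost a backward heat kernel. There we replace $u$ by a power of $u$ and use a Gaussian Poincaré inequality. The construction is in the spirit of relative entropy methods and of the monotonicity formulas of Giga–Kohn and Huisken. The phase plane description of $G$ goes back to [AG].

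Besides the existence of $G$ and linear parabolic theory, the proof of Theorem 1 uses two known facts.

**(F1)** Bounded solutions satisfy uniform interior Hölder estimates and are smooth where positive. Locally, nonnegative solutions are uniform limits of smooth positive solutions [DF, DGV, V].

**(F2)** A smooth solution $0<u\le2$ in $B_2\times(-2,0]$ satisfies $u_t\ge-K(n,m)u$ in $B_1\times[-1,0]$. This is the local Aronson–Bénilan estimate [LNVV].

## 2. The focusing profile

We use $y$ both for the vector $x/L$ and for its length. **A prime denotes $y\,d/dy$.**

### 2.1. Exact identities

For $y>y_0$ put
$$k=\frac{a'}a,\qquad \xi=\frac{by^2}a,\qquad z=\xi-\frac k{m-1},\qquad \nu=n+\gamma .$$
The pressure equation $v_t=v\Delta v+|\nabla v|^2/(m-1)$ gives
$$\xi'=(2-k)\xi,\qquad k'=(k-\beta)\xi-(n-2)k-\bar mk^2. \tag{2}$$
Equivalently,
$$k'=(k-\beta)z-k(k+\nu-2),\qquad z'=(2+\gamma)z-\bar mk\,(z-\nu/m). \tag{3}$$
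Also $|t|\,mG_t/G=\bar m b(k-\beta)$.

**Lemma 4.** The function $k$ decreases strictly from $+\infty$ to $\beta$, and
$$\frac\nu m\le z\le\frac\nu m\Big(\frac y{y_0}\Big)^{2+\gamma}. \tag{4}$$

*Proof.* Near $|x|=1$, $t=0$, the solution $G$ is bounded above and below, so its derivatives are bounded. The formula for $G_t/G$ then shows that $k\to\beta$ and $k'\to0$ as $y\to\infty$. By (2), $(k-\beta)\xi$ has a positive limit. Since $k'<0$ wherever $k=\beta$, it follows that $k>\beta$ everywhere.

The orbit of the planar system (2) is unbounded in both directions, since $\xi\to\infty$ at both ends. It therefore crosses the transversal segment $\{k=2,\ k'<0\}$ only once: two successive crossings would, by the Jordan curve theorem, trap one end in a bounded region. Hence $k=2$ at exactly one point.

At a critical point of $k$ we have $k''=(k-\beta)(2-k)\xi$. So critical points with $k>2$ are strict maxima, and those with $k<2$ are strict minima. The limits of $k$ at the two ends exclude both.

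Finally, $Y=g^mz$ vanishes at $y_0$ and satisfies $Y'=(2+\gamma)Y+\frac\nu m(g^m)'$. Thus
$$Y(y)=\frac\nu m\int_{y_0}^y(y/s)^{2+\gamma}\,d(g^m)(s),$$
which gives (4). ∎

Let $y_1$ be the point where $k=2$. Since $z$ is bounded near $y_0$, we have $a'(y_0)=(m-1)by_0^2$.

Let $H>0$ solve $H'=-zH$, and define, for $y>y_0$,
$$\Psi=(2-k)aH,\qquad \Theta=2b\nu-z .$$
With $B=\nu k-z/b$, equations (3) give $\Psi'=aHB$ and $B'+(k-z+n-2)B=-\xi\Theta/b$. Hence
$$b(\nu\Psi+\Psi')=\Theta aH,\qquad \Delta\Psi=-\Theta H. \tag{5}$$
Equations (3) also give
$$(y^{n-2}kaH)'=-b\beta\,y^nH. \tag{6}$$

Put $\Psi_0=a'(y_0)H(y_0)$, so that $\Psi(y_0)=-\Psi_0$ and $\Psi'(y_0)=\nu\Psi_0$. Extend $\Psi$ to $0<y<y_0$ by
$$\Psi=-\Psi_0(1+\nu I),\qquad I(y)=\int_y^{y_0}\Big(\frac{y_0}s\Big)^{n-2}\frac{ds}s .$$
The extension is $C^1$ across $y_0$, and in the punctured hole it satisfies
$$b(\nu\Psi+\Psi')=-b\nu(2+\gamma)\Psi_0I,\qquad \Delta\Psi=0. \tag{7}$$

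Our test function is $\psi(x,t)=L^{-\nu}\Psi(x/L)$. Note that $|t|\psi_t=L^{-\nu}b(\nu\Psi+\Psi')$.

### 2.2. Asymptotic regimes

From now on we work along a sequence of pairs $(n,m)$ with $m\ge1+\epsilon$ and $n+m\to\infty$. All statements concern sufficiently late terms. After passing to a subsequence, one of the following holds.

- **Case I:** $n$ is fixed and $m\to\infty$. Put $z_*=1/\log m$.
- **Case II:** $n\to\infty$, and $m$ is otherwise arbitrary. Put $z_*=\theta n$, where $\theta=1/(1+\epsilon/2)$.

Positive constants $c,C$ depend only on $n$ in Case I, and only on $\epsilon$ in Case II. We write $A\lesssim B$ for $A\le Cn^CB$.

The symbol $o$ denotes a quantity such that $n^p\,o\to0$ for every $p$. In Case I this just means that it tends to zero. Let
$$\Gamma(y)=(4\pi)^{-n/2}e^{-|y|^2/4}.$$

Let $y_2$ be the first point where $z=z_*$, and put $k_2=k(y_2)$. On $(y_0,y_2]$ we have
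$$\Theta\ge n-z_*\ge\tfrac32,\qquad k'\le-k(k+n-2-z_*).$$
The differential inequality gives
$$k\le z_*+\frac1{\log(y/y_0)}\quad\text{(Case I)},\qquad k\le\frac{cn}{(y/y_0)^{cn}-1}\quad\text{(Case II)}. \tag{8}$$
By (4), $\log(y_2/y_0)\ge c\log m$ in Case I, and $\log(y_2/y_0)\ge c$ in Case II. Therefore
$$\beta<k_2=o,\qquad y_1<y_2,\qquad (y_1/y_0)^n\lesssim1, \tag{9}$$
and $k_2\le C/\log m$ in Case I. In particular $\gamma<1$.

The function $\xi$ increases beyond $y_1$, and $\xi(y_2)<2bn$. Use the scaling $a(y)\mapsto\lambda^2a(y/\lambda)$ to place the point beyond $y_2$ where $\xi=2bn$ at $y=\sqrt{2n}$. Then $a(\sqrt{2n})=1$. Normalize $H$ by $H(\sqrt{2n})=\Gamma(\sqrt{2n})$, and put $y_3=k_2^{-1/4}$.

**Lemma 5.** We have $y_3^\beta=1+o$. On $[y_2,y_3]$,
$$a=1+o,\qquad z=y^2/2+o,\qquad H=(1+o)\Gamma .$$
For $y\ge y_3$ we have $z\ge yy_3/4$ and $1\le g^m\le y$. Moreover
$$\int_{y_0<|y|<y_2}H\,dy=o,\qquad\int_{y_2<|y|<y_3}H\,dy=1+o,\qquad\int_{|y|>y_3}g^mH\,dy=o,$$
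and
$$(m-1)\,n\,|B_{y_0}|\,H(y_0)=(1+o)\beta. \tag{10}$$

*Proof.* Beyond $y_2$ we have $\xi'\ge\xi$, so $\sqrt{2n}/y_2\le2n/z_*$. Hence $\log(y_3/y_2)\le C|\log k_2|$.

Since $0<k\le k_2$ on $[y_2,y_3]$, we obtain in turn
$$|\log a|\le Ck_2|\log k_2|,\qquad |z-y^2/2|\le C\sqrt{k_2}\,|\log k_2|,\qquad |\log(H/\Gamma)|\le C\sqrt{k_2}\,\log^2k_2 .$$
Also $\beta\log y_3\le k_2|\log k_2|=o$.

The bounds for $y\ge y_3$ follow from $\xi'\ge\xi$ and $k\le k_2$. They give $H(y)\le H(y_3)e^{-y_3(y-y_3)/4}$, and hence the tail estimate.

Since $(y^nH)'=(n-z)y^nH$, the first integral is at most $|S^{n-1}|y_2^nH(y_2)$. In Case I this is $o$ because $y_2\to0$. In Case II it is $o$ because, by Stirling's formula,
$$|S^{n-1}|y^n\Gamma(y)\asymp\sqrt n\,(se^{1-s})^{n/2}\qquad\text{when }y^2=2sn. \tag{11}$$
The same inner and tail bounds hold for $\Gamma$, which gives the middle integral.

Finally, (10) follows by integrating (6) from $y_0$ to $\infty$. ∎

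## 3. Reduction to a crossing problem

Write $P(r)=\max_{\overline B_r}v(\cdot,0)$. The main estimate is the following.

**Proposition 6.** For $n,m$ as in Theorem 1 there is $M=M(n,m)$ such that every smooth solution $0<u\le2$ in $B_2\times(-2,0]$ satisfies
$$P(r)\le M\big(v(0,0)+r^\beta\big),\qquad 0<r\le1 .$$

Suppose that this fails for every pair in a sequence as in §2.2. In Case II put $\delta=1/n$. In Case I let $\delta$ be a small constant, to be fixed in §5.

For each pair $(n,m)$ and each large $M$, take a solution that violates the estimate at some radius $r_*$. Let $r_1$ maximize $P(r)/r^\beta$ on $[r_*,1]$, and write the maximum as $(1+\delta)\lambda$. Then $\lambda\ge M/2$ and $v(0,0)\le P(r_1)/M$.

Replace $u$ by the solution $\lambda^{-1/(m-1)}u(x,t/\lambda)$. Now $P(1)\le2^{m-1}/\lambda$, so there is a first $r_2>r_1$ with $P(r_2)=(1-\delta)r_2^\beta$. Thus
$$\begin{aligned}P(r)&\le(1+\delta)r^\beta&&\text{on }[r_1,1],\text{ with equality at }r_1,\\ P(r)&\ge(1-\delta)r^\beta&&\text{on }[r_1,r_2],\text{ with equality at }r_2.\end{aligned} \tag{12}$$
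Given any $\eta>0$, by taking $M$ large and using (F2) we also have
$$u_t\ge-\eta u\ \text{ in }B_1\times[-1,0],\qquad r_2\le\eta,\qquad v(0,0)\le\eta r_1^\beta. \tag{13}$$

Constants $C_*$ may depend on $n,m$ and the other parameters, but not on $u$ or $\eta$. We choose $\eta$ last, separately for each pair, so that every product $C_*\eta$ that occurs is $o$.

Put $\tau=-\log|t|$. We consider the interval $\tau_0\le\tau\le\tau_1$ during which $L$ decreases from $r_2/y_3$ to $r_1$. It is nonempty, because the monotonicity of $P$ gives
$$(r_2/r_1)^\beta\ge\frac{1+\delta}{1-\delta}>y_3^\beta .$$
Define
$$U(y,\tau)=L^{-\gamma}u(Ly,t),\qquad \varrho=(U/g)^m\ \text{ for }|y|>y_0,\qquad \mathcal A=\{y_2<|y|<y_3\}.$$

**Lemma 7.** For $\tau_0\le\tau\le\tau_1$,
$$U^m\le C\ \text{ on }B_{y_3},\qquad \varrho\le1+C\delta\ \text{ for }y_2\le|y|\le1/L,\qquad\int_{\mathcal A}|\varrho-1|\,\Gamma\le C\sqrt\delta .$$
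At $\tau_0$ we have $\varrho\le1-\delta/2$ on $\mathcal A$. At $\tau_1$ we have $\int_{\mathcal A}|\varrho-(1+\delta)^{\bar m}|\,\Gamma=o$.

*Proof.* Fix $t$, and consider the solution $\hat u(y,s)=L^{-\gamma}u(Ly,|t|s)$ for $-1\le s\le0$. By (12) and (13),
$$\hat u^{m-1}\le e^{m\eta}(1+\delta)\max(|y|,1)^\beta .$$
At $\tau_0$ we also have $\hat u^{m-1}\le e^{m\eta}(1-\delta)y_3^\beta$ on $B_{y_3}$. All the pointwise claims follow from Lemma 5 and from the bound $a(y)\ge(y/\sqrt{2n})^\beta$ for $y\ge\sqrt{2n}$.

Put $D=e^{m\eta}(1+\delta)y_3^\beta=1+\delta+o$ and $Z=D^{\bar m}-\hat u^m$. In $B_{y_3}\times[-1,0]$ we have $0\le Z\le C$ and
$$Z_s-D\Delta Z=(D-\hat u^{m-1})\,m\hat u_s\ge-C_*\eta .$$
Choose $y_*\in\overline B_1$ with $\hat u^{m-1}(y_*,0)=P(L)/L^\beta$. By (12), $Z(y_*,0)\le C\delta$, and $Z(y_*,0)=o$ when $\tau=\tau_1$.

Let $\Gamma_*$ be the heat kernel of $D\Delta$ at time $1$, centred at $y_*$. The Dirichlet heat kernel of $B_{y_3}$ lies below $\Gamma_*$ and has mass at least $1-Cn/y_3^2=1-o$. Therefore
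$$\int_{B_{y_3}}Z(\cdot,-1)\,\Gamma_*\le Z(y_*,0)+o .$$
Since $1\le D\le1+C/n$ and $|y_*|\le1$, a Gaussian integration gives $\int\Gamma^2/\Gamma_*\le C$. By Cauchy–Schwarz,
$$\int_{B_{y_3}}Z(\cdot,-1)\,\Gamma\le C\big(Z(y_*,0)+o\big)^{1/2}.$$
This proves both integral claims. ∎

So $u$ starts below $G$ and ends above it, in an averaged sense. We will show that such a crossing is impossible.

## 4. The differential inequality

Let $\zeta(y)\ge0$ be a smooth radial function, to be chosen in §5. It will vanish on $B_{y_2}$, and equal its maximum $\Lambda\lesssim1$ outside a ball of radius less than $y_3$. Put
$$w(s)=\min\{s^{-1/\bar m},2\},\qquad f=\int_1^\varrho s^{\zeta}w(s)\,ds,\qquad A=\int_1^\varrho s^{\zeta}\big(1-w(s)\big)\,ds\ge0 .$$

On $(0,2]$ we have $\frac12\le w\le2$ and $c|1-s|\le|1-w|\le C|\log s|$. Let $\ell=\min\{|\varrho-1|,(1+\zeta)^{-1}\}$. It follows that, for $0<\varrho\le1+(1+\zeta)^{-1}$,
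$$|f|\asymp\ell,\qquad A\asymp\ell^2,\qquad\Big|\int_1^\varrho s^\zeta\big(|\log s|+\log^2s\big)ds\Big|\le CA, \tag{14}$$
with constants independent of $\zeta$.

Fix a radially nonincreasing cutoff $\vartheta\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. Let $d\mu=\vartheta(Ly)\,g^mH\,dy$, and define
$$\mathcal F(\tau)=m\int_{B_{y_1}}\Psi\,(U-g)\,dy+\int_{|y|>y_1}(2-k)f\,d\mu .$$
Write $\mathcal F=\mathcal F_{\rm in}+\mathcal F_{\rm out}$ for the contributions of $|y|<y_2$ and $|y|>y_2$.

With $S=U^m-g^m-ma(U-g)\ge0$, put
$$\mathcal D=\int_{B_{y_0}}m\Psi_0IU\,dy+\int_{y_0<|y|<y_1}HS\,dy+\int_{y_1<|y|<y_2}A\,d\mu,$$
$$\mathcal K=\int_{|y|>y_2}a\zeta\varrho^{\zeta-1}|\nabla\varrho|^2d\mu .$$

**Lemma 8.** The function $\mathcal F$ is absolutely continuous, and
$$\frac{d\mathcal F}{d\tau}\le-c\,\mathcal D+\mathcal I+C_*\big(L+U^m(0,\tau)\big),\qquad \mathcal I:=\int_{|y|>y_2}W\,d\mu-\mathcal K .$$
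Here $W=(z-n+o)A+W_\zeta$, where
$$W_\zeta=(2-k)\int_1^\varrho s^\zeta\Big[\big(w\,b\,y\cdot\nabla\zeta+a\Delta\zeta+2a\nabla\zeta\cdot\nabla\log\Psi\big)\log s+a|\nabla\zeta|^2\log^2s\Big]ds .$$

*Proof.* In the original variables $\mathcal F=\int\vartheta e\,dx$, where $e=m\psi(u-G)$ for $|y|<y_1$ and $e=\psi Gf$ for $|y|>y_1$. Both expressions vanish at $|y|=y_1$.

*The region $0<|y|<y_1$.* Put $J=\psi\nabla(u^m-G^m)-(u^m-G^m)\nabla\psi$. Then
$$e_t=\operatorname{div}J+(u^m-G^m)\Delta\psi+m\psi_t(u-G).$$
There is no surface term at $y_0$, because $G^m$ and $\psi$ are $C^1$ there. Multiply by $|t|L^n$. By (7) and (5), the last two terms become $-b\nu(2+\gamma)m\Psi_0IU$ for $|y|<y_0$, and $-\Theta HS$ for $y_0<|y|<y_1$.

*The region $|y|>y_1$.* Put $p(s)=\psi s^\zeta>0$; derivatives of $p$ in $x$ and $t$ are taken at fixed $s$. Define
$$J=G^mp(\varrho)\nabla\varrho-\int_1^\varrho\big(G^m\nabla p-p\nabla G^m\big)ds .$$
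This agrees with the previous formula where $\zeta=0$. Differentiation gives
$$\operatorname{div}J=p(\varrho)\big(\Delta u^m-\varrho\Delta G^m\big)+G^m\psi\zeta\varrho^{\zeta-1}|\nabla\varrho|^2-\int_1^\varrho\big(G^m\Delta p-mpG_t\big)ds,$$
$$e_t=p(\varrho)\,Gw(\varrho)\varrho_t+\int_1^\varrho w\,(Gp)_t\,ds .$$
Since $0<w(\varrho)\varrho^{1/\bar m}\le1$ and $u_t\ge-\eta u$,
$$\begin{aligned}Gw(\varrho)\varrho_t&=w(\varrho)\varrho^{1/\bar m}\,mu_t-m\varrho w(\varrho)G_t\\&\le\Delta u^m-\varrho\Delta G^m+m\varrho\big(1-w(\varrho)\big)G_t+m\eta u .\end{aligned}$$

Write $p(\varrho)\varrho(1-w(\varrho))$ as the integral of its $s$-derivative from $1$ to $\varrho$. With $s_0=2^{-\bar m}$, we have $w/\bar m+s\,dw/ds=(2/\bar m)\mathbf 1_{s<s_0}$. Combining these formulas gives
$$\begin{aligned}e_t\le{}&\operatorname{div}J-G^m\psi\zeta\varrho^{\zeta-1}|\nabla\varrho|^2+m\eta u\,p(\varrho)\\&+\int_1^\varrho\Big\{G\big(wp_t+G^{m-1}\Delta p\big)+mG_t\,p\Big[\zeta(1-w)-\frac2{\bar m}\mathbf 1_{s<s_0}\Big]\Big\}ds .\end{aligned}$$
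By (5), $|t|L^n$ times the last integral equals $g^mH$ times
$$-\Theta A+W_\zeta+b(2-k)(k-\beta)\Big[\bar m\zeta A+2\int_{\min(\varrho,s_0)}^{s_0}s^\zeta ds\Big]. \tag{15}$$

The integral in (15) is at most $A$, and $2b(2-k)(k-\beta)\le1$. For $|y|<y_2$ we have $\zeta=0$ and $\Theta\ge3/2$, so (15) is at most $-A/2$. For $|y|>y_2$ we have $k=o$ and $\Theta\ge n-z$, so (15) is at most $W$. The gradient term contributes at most $-\mathcal K$.

*Errors.* Multiply by $\vartheta$ and integrate. The pole of $\Psi$ at the origin contributes at most $C_*U^m(0,\tau)$. The term containing $\eta$ contributes at most $C_*|t|\le C_*L$.

On the support of $\nabla\vartheta$ we have $\zeta=\Lambda$, and
$$J=G^m\psi\nabla j-j\,(G^m\nabla\psi-\psi\nabla G^m),\qquad j=\int_1^\varrho s^\Lambda ds .$$
Here $j$ is bounded and $|y|\ge1/(2L)$. Integrate the term with $\nabla j$ by parts once more. The exponential decay of $H$ then bounds the cutoff error by $C_*L$. ∎

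**Lemma 9.** $\mathcal F_{\rm in}=o$ and $\mathcal F_{\rm in}^2\le o\,\mathcal D$.

*Proof.* On $y_1<|y|<y_2$ we have $g\le1$ and $g^m|f|\le2|U^m-g^m|\le C$. Also $A\ge c\min(|f|,f^2)$, by (14) if $\varrho\le2$, and because $A\ge c\varrho$ otherwise. Hence $(g^mf)^2\le Cg^mA$. Since $\int H=o$ over this region, both claims hold for its contribution, the second by Cauchy–Schwarz.

It remains to treat $B_{y_1}$. Put $Q=m|U-g|\le Cm$, and extend $I$ by $I=\log(y/y_0)$ for $y>y_0$. Then $I\ge|\log(y/y_0)|$ everywhere.

On $[y_0,y_1]$, the function $y^{n-2}kaH$ is constant up to a factor $1+o$, by (6) and Lemma 5. Also $0<z\le n$ and $(y_1/y_0)^n\lesssim1$. Hence, up to factors $Cn^C$, the following are comparable on this interval:
$$H\ \text{ and }\ H(y_0),\qquad kaH\ \text{ and }\ \Psi_0,\qquad aH\ \text{ and }\ \Psi_0I,\qquad k\ \text{ and }\ 1/I .$$
Evaluating $kaH$ at $y_1$ gives $\Psi_0\lesssim H(y_0)$. By (10),
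$$V:=m\Psi_0|B_{y_1}|\lesssim\beta=o .$$

The inequality $(1+q/m)^m-1-q\ge c\min(|q|,q^2)$, valid for $q\ge-m$, gives $S\ge ca\min(Q,Q^2/g)$. Let $E_1=\{y_0<|y|<y_1,\ Q\le g\}$ and $E_2=B_{y_1}\setminus E_1$. Then
$$\Psi_0\Big(\int_{E_1}\frac{IQ^2}g+\int_{E_2}IQ\Big)\lesssim\mathcal D,\qquad\int_{B_{y_1}}|\Psi|Q\lesssim\Psi_0\Big(\int_{E_1}Q+\int_{E_2}(1+I)Q\Big).$$

We have $\int_{B_{y_1}}I\lesssim|B_{y_1}|$, so $\int_{B_{y_1}}|\Psi|Q\lesssim V$. This is the first claim.

For the second claim, $kg=(m-1)g'$ gives $\int_{E_1}g/I\lesssim m|B_{y_1}|$. Apply Cauchy–Schwarz to $\int_{E_1}Q$, and to $\int_{E_2}IQ$ using $Q\le Cm$. For the remaining term, note that $|\{I\le s\}\cap B_{y_1}|\le2ns|B_{y_1}|$. Thus, for every $s>0$,
$$\int_{E_2}Q\le Cmns|B_{y_1}|+s^{-1}\int_{E_2}IQ .$$
Optimizing in $s$ and adding the three bounds gives $\int_{B_{y_1}}|\Psi|Q\lesssim\sqrt{V\mathcal D}$. ∎

## 5. The outer region

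**Lemma 10.** One can choose $\zeta$, and in Case I the constant $\delta$, so that $\mathcal I\lesssim\mathcal F_{\rm out}^2$ on $[\tau_0,\tau_1]$.

In this section all $\mu$-integrals are restricted to $|y|>y_2$. Our choices will satisfy $C\delta\le(1+\Lambda)^{-1}$, so (14) applies and $f^2\asymp A$. On the support of $\nabla\zeta$, Lemma 5 and the formula for $\Psi'$ give
$$a=1+o,\qquad \nabla\log\Psi=-y/2+o .$$

Both cases use a Hardy inequality. Let $0\le\varphi\le1$ be radial, Lipschitz, and supported where $\zeta=\Lambda$. For $\sigma>0$,
$$\int\varphi\big((1-\sigma)z-n-1\big)f^2d\mu\le\frac C{\sigma\Lambda}\,\mathcal K+\int f^2\,y\cdot\nabla\varphi\,d\mu. \tag{16}$$
To prove it, integrate the divergence of $y\,\vartheta(Ly)\varphi f^2g^mH$, using
$$\operatorname{div}(y\,g^mH)=(n+\bar mk-z)g^mH .$$
The term with $\nabla\vartheta$ has a favourable sign. The cross term is handled by Young's inequality, since on the support of $\varphi$ we have $|y|^2\le Caz$ and $|\nabla f|^2\le C\varrho^{\Lambda-1}|\nabla\varrho|^2$.

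### Proof in Case II

Fix $\theta<\theta_1<\theta_2<1$. Let
$$\Lambda=n^{3/4},\qquad \zeta=\Lambda\,\chi(|y|^2/2n),$$
where $\chi$ is a fixed smooth nondecreasing function that vanishes on a neighbourhood of $[0,\theta]$ and equals $1$ on $[\theta_1,\infty)$.

By (14), $|W_\zeta|\le C\Lambda A$. Hence $W\le-cnA$ for $|y|^2\le2\theta_2n$, and $W\le(z-n+1)A$ elsewhere. Put
$$\mathcal N=\int A\,d\mu,\qquad\mathcal N_0=\int_{|y|^2<2\theta_2n}A\,d\mu,\qquad\mathcal T=\int(z-n)_+A\,d\mu .$$
Then
$$\mathcal I\le-\mathcal K-cn\,\mathcal N_0+\mathcal T+\mathcal N. \tag{17}$$

Apply (16) with $\sigma=1/(2\sqrt n)$ and $\varphi=\min\{(|y|^2/2-n)_+/\sqrt n,\,1\}$. This gives
$$\mathcal T\le C\sqrt n\,\big(\Lambda^{-1}\mathcal K+\mathcal N\big). \tag{18}$$

Let $\phi$ be a fixed cutoff function of $|y|^2/2n$, supported in $[\theta_1,3]$ and equal to $1$ on $[\theta_2,2]$. Then
$$\mathcal R:=\int_{\{\phi<1\}}A\,d\mu\le\mathcal N_0+2\mathcal T/n .$$
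The Gaussian Poincaré inequality, whose constant does not depend on $n$, applied to $\phi f$ gives
$$\mathcal N\le C\Big(\mathcal R+\Lambda^{-1}\mathcal K+\Big(\int\phi f\,\Gamma\Big)^2\Big).$$
By Lemma 5 and Cauchy–Schwarz,
$$\Big(2\int\phi f\,\Gamma-\mathcal F_{\rm out}\Big)^2\le C\mathcal R+o\,\mathcal N .$$

Together with (18), these bounds give $\mathcal N\le C(\mathcal N_0+\Lambda^{-1}\mathcal K+\mathcal F_{\rm out}^2)$. Insert this into (18) and (17). Since $\sqrt n/\Lambda\to0$, we obtain $\mathcal I\le C\sqrt n\,\mathcal F_{\rm out}^2$. ∎

### Proof in Case I

We choose, in this order, a large $R$, a small $\kappa$, and a small $\delta$. Constants $C$ do not depend on these parameters; any dependence is shown by subscripts.

**Step 1: a weighted Poincaré inequality.** For $q\in H^1(B_{R+2})$, with integrals over $B_{R+2}$,
$$\int(1+|y|^4)q^2\,\Gamma\le C\int|y|^2|\nabla q|^2\,\Gamma+C\Big(\int q\,\Gamma\Big)^2. \tag{19}$$
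Indeed, the field $X=(1-|y|^2/2n)\,y\,\Gamma$ points inward on $\partial B_{R+2}$, and
$$\operatorname{div}X=\tfrac1n\big[(n-|y|^2/2)^2-|y|^2\big]\Gamma .$$
This is at least $c(1+|y|^4)\Gamma$ outside a fixed annulus $\{1<|y|<R_0(n)\}$.

Integrating $\operatorname{div}(q^2X)$ therefore bounds the left side of (19) by the gradient term plus $C\int_{1<|y|<R_0}q^2$. Apply this bound to $q-\bar q$, where $\bar q$ is the mean of $q$ over the annulus, and use the Poincaré inequality there. Finally, $\bar q^2\le C(\int q\Gamma)^2+C\int(q-\bar q)^2\Gamma$. This proves (19).

**Step 2: the choice of $\zeta$.** Take a smooth $\chi:[0,\infty)\to[0,1]$ such that:

- $\chi$ vanishes near $0$, and $0\le\chi'=y\,d\chi/dy\le R^{-2}$ on $(0,1)$;
- $\chi=1$ on $[1,R]$;
- $\chi$ is nonincreasing on $[R,\infty)$ and vanishes on $[R+1,\infty)$.

Put $\zeta(y)=\frac12\int_0^{|y|}s\chi(s)\,ds$. Then $\Lambda\asymp R^2$, and
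$$2\Delta\zeta-y\cdot\nabla\zeta=\chi\,(n-|y|^2/2)+\chi' .$$

Let $\Omega=\{y_2<|y|<R+2\}$. At points of $\Omega$ where $|\varrho-1|\le\kappa$, Taylor expansion at $\varrho=1$ gives
$$W=\big[(1-\chi)(|y|^2/2-n)+\chi'+O_R(\kappa)+o\big]A .$$
For small $\kappa$ it follows that, at these points,
$$W\le\big[-(1-\chi)\mathbf 1_{B_1}+CR^{-2}(1+|y|^4)\big]A. \tag{20}$$

Choose $\rho\in(0,1)$ just beyond the left endpoint of the support of $\chi$. Then $\zeta(\rho)>0$ and $\chi(\rho)\le\frac12$. Moreover $\chi$ and $\chi'$ are so small on $B_\rho$ that (14) gives $W\le-A$ there, with no lower bound on $\varrho$ needed.

We take $C\delta\le\kappa\le(1+\Lambda)^{-1}$. Then (20) holds on all of $\Omega$ except possibly on
$$E=\{\rho<|y|<R+2,\ \varrho<1-\kappa\},$$
where $|W|\le C_R$.

Define
$$\mathcal G=\mathcal K+\int_{B_1}(1-\chi)A\,d\mu,\qquad\mathcal N=\int_\Omega(1+|y|^4)A\,d\mu,\qquad\mathcal T=\int_{|y|>R+2}zA\,d\mu .$$
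Use (16) with $\sigma=\frac12$ and with $\varphi$ increasing linearly from $0$ to $1$ on $[R+1,R+2]$. It gives $\mathcal T\le CR^{-2}(\mathcal G+\mathcal N)$. Hence
$$\mathcal I\le-\mathcal G+CR^{-2}(\mathcal G+\mathcal N)+C_R|E|. \tag{21}$$

**Step 3: the exceptional set.** Put $h=\max(\varrho-1,-\kappa)$. Then $h^2\le CA$ on $\Omega$, and $\int_\Omega\zeta|\nabla h|^2\Gamma\le C\mathcal K$. The Sobolev inequality on $\{\rho<|y|<R+2\}$ gives
$$\kappa^2|E|^{1-1/n}\le\|h\|^2_{L^{2n/(n-1)}}\le C_R(\mathcal G+\mathcal N).$$
By Lemma 7, $|E|\le C_{R,\kappa}\sqrt\delta$. Therefore
$$|E|\le C_{R,\kappa}\,\delta^{1/(2n)}(\mathcal G+\mathcal N). \tag{22}$$

**Step 4: conclusion.** Let $\phi=(2\chi-1)_+$ on $B_1$, and $\phi=1$ on $B_{R+2}\setminus B_1$. Then $\phi=0$ on $B_\rho$, and
$$1-\phi\le2(1-\chi)\mathbf 1_{B_1},\qquad|y||\nabla\phi|\le2R^{-2},\qquad|y|^2\phi^2\le C\zeta .$$
For the last bound, note that if $y\le1$ and $\chi(y)\ge\frac12$, then $\chi\ge\frac14$ on $[y/2,y]$.

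On $\{\phi>0\}\setminus E$ we have $A\le Ch^2$ and $|f-h|\le C_R\kappa|h|$. By Lemma 5 and Cauchy–Schwarz,
$$\Big(2\int_\Omega\phi h\,\Gamma-\mathcal F_{\rm out}\Big)^2\le C(\mathcal G+\mathcal T)+(C_R\kappa^2+o)\,\mathcal N+C_R|E| .$$
Applying (19) to $q=\phi h$ now gives
$$\mathcal N\le C(\mathcal G+\mathcal F_{\rm out}^2)+(CR^{-2}+C_R\kappa^2+o)\,\mathcal N+C_R|E| .$$

Choose $R$ large, then $\kappa$ small, and then $\delta$ so small that, by (22), each term $C_R|E|$ is at most $R^{-2}(\mathcal G+\mathcal N)$. We obtain $\mathcal N\le C(\mathcal G+\mathcal F_{\rm out}^2)$. Then (21) gives $\mathcal I\le\mathcal F_{\rm out}^2$. ∎

## 6. Proof of the main theorem

**Proof of Proposition 6.** We have $\mathcal F_{\rm out}^2\le2\mathcal F^2+2\mathcal F_{\rm in}^2$. By Lemma 9, the term $-c\,\mathcal D$ in Lemma 8 absorbs $Cn^C\mathcal F_{\rm in}^2$. With Lemma 10 we get
$$\frac{d\mathcal F}{d\tau}\le C_*\mathcal F^2+C_*\big(L+U^m(0,\tau)\big).$$

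Put $e_0=e^{-b\beta(\tau-\tau_0)}$ and $e_1=e^{-b\beta(\tau_1-\tau)}$. By (13), $L\le\eta e_0$ and $U^{m-1}(0,\tau)\le2\eta e_1$. So, for a fixed constant $C_*$,
$$\frac{d\mathcal F}{d\tau}\le C_*\mathcal F^2+C_*\eta\,(e_0+e_1). \tag{23}$$

Next we evaluate $\mathcal F$ at the endpoints. For $|y|>y_2$, both $|f|$ and $|\partial f/\partial\varrho|$ are at most $C$. By Lemmas 5 and 9, the complement of $\mathcal A$ contributes $o$ to $\mathcal F$. Lemma 7 and (14) then give
$$\mathcal F(\tau_0)\le-c\delta,\qquad\mathcal F(\tau_1)\ge c\delta .$$

Consider the barrier
$$\mathcal B=\frac{2C_*\eta}{b\beta}\,(e_1-e_0).$$
It satisfies
$$\frac{d\mathcal B}{d\tau}=2C_*\eta\,(e_0+e_1),\qquad \mathcal B^2\le\Big(\frac{2C_*\eta}{b\beta}\Big)^2(e_0+e_1).$$
For small $\eta$, independently of the length $\tau_1-\tau_0$, it is a supersolution of (23) with $|\mathcal B|<c\delta$.

Since $\mathcal F(\tau_0)<\mathcal B(\tau_0)$, ODE comparison gives $\mathcal F(\tau_1)\le\mathcal B(\tau_1)<c\delta$. This is a contradiction. ∎

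**Proof of Theorem 1.** By (F1), we may assume that $u$ is smooth and $0<u\le2$ in $B_3\times(-3,0]$. Fix $(x_0,t_0)\in B_1\times(-1,0]$, and put $r=(u(x_0,t_0)/2)^{1/\gamma}\le1$. The solution
$$\hat u(y,s)=r^{-\gamma}u(x_0+ry,\ t_0+r^{2-\beta}s)$$
equals $2$ at the origin. By Proposition 6 and (F2), it is bounded by $C(n,m)$ in $B_1\times[-1,0]$.

By (F1), $\hat u\ge1$ in a smaller backward cylinder whose size depends only on $n,m$. Schauder estimates give $|\nabla\hat u|+|\hat u_s|\le C(n,m)$ at the origin. Scaling back,
$$|\nabla u|\le C(n,m)\,u^{1-1/\gamma},\qquad|u_t|\le C(n,m)\,u^{1-(2-\beta)/\gamma}$$
at $(x_0,t_0)$. These are the asserted bounds. ∎

## 7. The remaining proofs

**Proof of Proposition 2.** Consider Case I. By (4), $z\le C/m$ on $[y_0,e^2y_0]$. Beyond that interval $k\le1$ by (8), so $z\le\xi\le\xi'$. Thus $\int_{y_0}^{y_2}z\,dy/y=o$, and $H=(1+o)(4\pi)^{-n/2}$ on $[y_0,y_2]$.

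By (6) and Lemma 5, $y^{n-2}a'\sim my_0^n/2$ uniformly on this interval. Integrating up to $y_2$, where $a=1+o$, and using (10), we find
$$\frac m2\,y_0^n\int_{y_0}^{y_2}y^{1-n}dy\to1,\qquad\beta\sim m\,|S^{n-1}|(4\pi)^{-n/2}y_0^n .$$
For $n\ge3$ the first relation gives $my_0^2\to2(n-2)$, and the claim follows.

For $n=2$ we get $\beta\log(y_2/y_0)\to1$, with $y_0^2\sim2\beta/m$ and $y_2^2\sim2/\log m$. Hence $\beta\sim2/\log m$.

Now fix $m$ and let $n\to\infty$. By (8), $k=o$ beyond $\tilde y=y_0e^{1/\sqrt n}$, and by (4), $z(\tilde y)\sim n/m$. The proof of Lemma 5 then gives $\tilde y^2\sim2n/m$ and $H(\tilde y)\sim\Gamma(\tilde y)$. On $[y_0,\tilde y]$, the function $\log(y^nH)$ changes by $O(\sqrt n)$. The claim follows from (10) and (11). ∎

**Proof of Corollary 3.** We follow the iteration of [AMU], with Proposition 6 as the new input. Put $\alpha=2-(m-1)\sigma$ and $Q_\lambda=B_\lambda\times(-\lambda^\alpha,0]$. The rescaling
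$$u_\lambda(x,t)=\lambda^{-\sigma}u(\lambda x,\lambda^\alpha t)$$
multiplies the norm of the source by at most $\lambda^{2-m\sigma-n/q-\alpha/r}$. For $\lambda\le1$ this factor is at most $1$, by the hypothesis on $\sigma$. After a translation and a preliminary scaling as in [AMU], we may assume that $0\le u\le1$ in $Q_1$ and that $\|F\|$ is as small as we wish.

By Proposition 6, (F1) and (F2), a solution $0\le\phi\le1$ of (1) in $Q_{1/2}$ satisfies
$$\sup_{Q_\lambda}\phi\le C_*\big(\phi(0,0)+\lambda^\gamma\big)$$
for small $\lambda$. Since $\sigma<\gamma$, we can fix $\lambda,\kappa>0$ with $C_*(2\kappa+\lambda^\gamma)+\kappa\le\lambda^\sigma$.

The approximation lemma in [AMU, §2] states that, for $\|F\|$ small, $u$ is within $\kappa$ of a solution of (1), uniformly in $Q_{1/2}$. Its compactness proof preserves the bounds $0\le\phi\le1$. Thus $u(0,0)\le\kappa$ implies $u_\lambda\le1$ in $Q_1$.

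Iterate this implication. If it applies at every step, then $u(x,0)\le C_*|x|^\sigma$, as required.

Otherwise, let $j$ be the first index with $u_{\lambda^j}(0,0)>\kappa$. The preceding steps give $|u(x,0)-u(0,0)|\le C_*|x|^\sigma$ for $|x|\ge\lambda^j$, and also $u_{\lambda^j}\le1$ in $Q_1$.

By the interior Hölder estimate for the inhomogeneous equation (see [AMU, DGV]), $u_{\lambda^j}\ge\kappa/2$ in a backward cylinder of fixed size. There it solves a uniformly parabolic equation with Hölder continuous coefficients. Since $\sigma<\min\{1,\,2-n/q-2/r\}$, linear theory gives a uniform $C^\sigma$ bound in $x$. Scaling back covers $|x|\le\lambda^j$. ∎
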